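# Beyond the square-root barrier: Möbius signs and smooth numbers in every progression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix κ < 1/4. We prove that, for large q, every reduced class modulo q contains integers below $q^2\exp(-(\log q)^\kappa)$ with either sign of the Möbius function. We also prove that, for fixed η > 0 and large x, every interval $[x,\,x+\sqrt x\exp(-(\log x)^\kappa)]$ contains $x^\eta$-smooth numbers. Neither statement was known under the generalized Riemann hypothesis.

## 1. Introduction

How early does every residue class display the multiplicative behaviour of the integers? For large q, the explicit prime number theorem of Bennett, Martin, O'Bryant and Rechnitzer [1] requires $x\ge\exp(0.03\sqrt q\log^3q)$, because of a possible exceptional zero. That obstacle has now been removed. OpenAI [2] proved the following statement with $\sigma_0=7/8$, and Alpöge and Claude proved it with $\sigma_0=1/2$ (see [3]).

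> **(Z)** There is $\sigma_0<1$ such that no Dirichlet L-function vanishes in $\Re s>\sigma_0$.

What remains is the square-root barrier. Even square-root cancellation in each character sum gives nothing for a progression in $[1,x]$ with fewer than $\sqrt x$ terms. The best previous results stop at this barrier.

* Matomäki and Teräväinen [4], improving on Ford and Radziwiłł [5], found both signs of μ in every reduced class modulo q below $q^{2+o(1)}$. Their precise bound always exceeds $q^2$.
* Matomäki and Radziwiłł [6] found $x^\eta$-smooth numbers in $[x,x+C(\eta)\sqrt x]$. Soundararajan [7] had obtained this under the Riemann hypothesis. The constant $C(\eta)$ prevents an application to the Hasse interval, which is the interval relevant to Lenstra's factoring method [8]; see [9, §6.2].

We cross the barrier for every individual progression.

**Theorem 1.** *Fix $0<\kappa<1/4$ and $\eta>0$. Let x be large. Let $\mathcal A_0\subset[1,x]$ be an arithmetic progression whose terms are coprime to its difference q, with*
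$$|\mathcal A_0|\ge\sqrt x\,\exp(-(\log x)^\kappa).$$
*Then, for each choice of sign, $\mathcal A_0$ contains at least $|\mathcal A_0|x^{-o(1)}$ integers n that are $x^\eta$-smooth and satisfy $\mu(n)=\pm1$.*

The only recent input is (Z), for any $\sigma_0<1$. If $q\le\exp\sqrt{\log x}$ and the sign is not prescribed, the proof does not use (Z).

**Corollary 2.** *Fix $0<\kappa<1/4$. For large q, every reduced class modulo q contains $n_+,n_-\le q^2\exp(-(\log q)^\kappa)$ with $\mu(n_\pm)=\pm1$.*

**Corollary 3.** *Fix $0<\kappa<1/4$ and $\eta>0$. For large x, the interval $[x,\,x+\sqrt x\exp(-(\log x)^\kappa)]$ contains an $x^\eta$-smooth integer. For large p, the Hasse interval $(p+1-2\sqrt p,\,p+1+2\sqrt p)$ contains $p^{1/2-o(1)}$ integers that are $p^\eta$-smooth.*

Both follow at once, after increasing κ slightly. Corollary 3 is independent of (Z). The method needs small prime factors, so it does not produce primes. Its gain is also smaller than a power of x.

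**Method.** For b slightly below $\sqrt x$, the cofactors m with $mb\in\mathcal A_0$ form a very short progression. These short progressions are a sparse family, so theorems about almost all progressions do not control them. We dilate by a prime r and show that the condition $r\mid n$ can be replaced by its mean $1/r$. Averaging over r then fills out the family.

The dilation is Tao's idea [10]. Its spectral treatment is due to Helfgott and Radziwiłł [11] and was developed by Pilatte [12]. I credit the idea of padding by lists of auxiliary primes to OpenAI's 2026 preprints on two-point correlations and dilation graphs. No result from these works is used. The expansion estimate needed here follows from a short matrix inequality, Lemma 6.

## 2. Setup and the main estimate

Implied constants and $o(1)$ terms depend only on fixed parameters. We write $\mathbb E_n$ for the mean of a periodic function of n, and $\rho=\varphi(q)/q$. Section 5 reduces Theorem 1 to progressions
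$$\mathcal A=\{x+qt:0\le t<N\},\qquad (x,q)=1,\qquad qN\le x/\log x,$$
where $J=\lceil(\log x)^\kappa\rceil$ and $N=\sqrt x\,e^{-2J}$.

### Parameters

Since κ < 1/4, the prime number theorem and the pigeonhole principle give $P\in[10\log x,20\log x]$ with the following property. The interval $[P,(1+1/J)P]$ contains disjoint sets $\mathcal P_1,\dots,\mathcal P_J$, each consisting of $k=\lceil\sqrt P\log P\rceil$ primes not dividing q. Put
$$L=P^{J/2},\qquad B=N/L,\qquad X=x/B,\qquad \varepsilon=\frac N{4X}=\frac{e^{-4J}}{4L},\qquad \Gamma=(5P/k)^J.$$
Then $\sqrt x\le X=x^{1/2+o(1)}$, and
$$\frac x{X^2}=\frac{4\varepsilon}L,\qquad \frac{qL}X\le\frac1{\log x},\qquad \frac\Gamma L\le\frac\Gamma{\varepsilon L^2}\le e^{-2J}.\tag{1}$$

Fix $\kappa<\kappa_1<\kappa_2<1/4$. The letter s ranges over the integers in $[(\log x)^{\kappa_1},(\log x)^{\kappa_2}]$. Thus L, $1/\varepsilon$ and $\log x$ are all $2^{o(s)}$.

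Let $\mathcal E_s$ and $\mathcal R_s$ be the sets of primes not dividing q in $(2^s,\frac32 2^s]$ and $(\frac32 2^s,2^{s+1}]$ respectively. Put
$$\mathcal R=\bigcup_s\mathcal R_s,\qquad w_s=\sum_{r\in\mathcal R_s}\frac1r,\qquad \mathcal L=\sum_sw_s\asymp\log\log x.$$

### Marks

A random *mark of type s* is a product $c=p_0p_1\cdots p_J$, where $p_0\in\mathcal E_s$ and $p_i\in\mathcal P_i$ are independent and uniform. Its small part $c^\flat=p_1\cdots p_J$ lies in $[L^2,3L^2]$. Define
$$\nu(n)=\mathbb E\,c^\flat1_{c^\flat\mid n},\qquad \beta_s(n)=\mathbb E\,p_01_{p_0\mid n},\qquad \nu_s(n)=\nu(n)\beta_s(n)=\mathbb E\,c1_{c\mid n}.$$
If $g=(c,c')$ and $(v,cc')=1$, then
$$\mathbb E_n\big[c1_{c\mid n}\,c'1_{c'\mid n+vh}\big]=g1_{g\mid h}.\tag{2}$$
For each fixed mark c and a random mark c′ of the same type,
$$\mathbb E_{c'}\gcd(c^\flat,c'^\flat)\le(1+2P/k)^J\le\Gamma,\qquad \mathbb E_{c'}\gcd(c,c')\ll s\Gamma.\tag{3}$$

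### Detecting divisors

For positive n coprime to q, let $\bar n$ be its inverse modulo q and put
$$\Theta(n)=\frac{x\bar n}q-\frac x{qn}\in\mathbb R/\mathbb Z.$$
If $nb=x+qt$, then $\Theta(n)=t/n$. Also, for $(d,q)=1$,
$$d\,\Theta(dn)=\Theta(n),\qquad \Theta(n+qj)=\Theta(n)+\frac{xj}{n(n+qj)}.\tag{4}$$

Fix a smooth function $u:\mathbb R\to[0,1]$ that is positive exactly on $(1,2)$. Set
$$U(\theta)=\varepsilon^{-1}\sum_{j\in\mathbb Z}u\big((\theta+j)/\varepsilon\big),\qquad Y_d(n)=u\Big(\frac n{dX}\Big)U(d\Theta(n)),$$
with $Y_d(n)=0$ unless $n>0$ and $(n,q)=1$. Write $Y=Y_1$. We have $\int_0^1U\le1$ and $\widehat U(j)\ll_A(1+\varepsilon|j|)^{-A}$. By (4), $Y_{dr}(dn)=Y_r(n)$ when $(d,q)=1$.

If $Y(m)\ne0$, then m divides exactly one element of $\mathcal A$. Write this element as $m\,b(m)$. Define
$$Z_s(b;f)=\sum_{m:\,b(m)=b}Y(m)\nu_s(m)f(m),\qquad S_s(f)=\frac\varepsilon L\sum_b|Z_s(b;f)|^2.$$
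Without cancellation, $S_s(f)$ would have size $\rho X$.

Fix δ > 0. Call $f:\mathbb N\to\mathbb C$ *admissible* if it has the following three properties.

* **(A1)** $|f(n)|\le1$ for $n\le x$.
* **(A2)** For each prime $p\le\exp((\log x)^{1/4})$ there is $\sigma_p$ of modulus 1 with $f(pn)=\sigma_pf(n)$ for all n.
* **(A3)** $\big|\sum_{n\le y}f(n)\chi(n)n^{it}\big|\le x^{1/2-\delta}$ whenever $y\le x^{1/2+\delta}$, $|t|\le x^2$, and χ is a character modulo $q^2h$ with $1\le h\le\exp((\log x)^{1/4})$.

**Proposition 4.** *If f is admissible, then $\sum_sw_sS_s(f)\ll\rho X\sqrt{\mathcal L}$.*

This proposition does not use (Z).

## 3. Two lemmas

**Lemma 5 (equidistribution).** *Let $\Lambda\ge2$. Let $\Psi(t,\theta)$ be a function on $\mathbb R\times\mathbb R/\mathbb Z$, supported in $\sqrt x\le t\le\Lambda\sqrt x$, bounded by Λ, and Λ-Lipschitz in $(t/\sqrt x,\theta)$. Let G be a function on $\mathbb Z$, bounded by Λ, whose period is at most Λ and coprime to q. Then*
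$$\sum_{(n,q)=1}\Psi(n,\Theta(n))G(n)=\rho\,\mathbb E_nG(n)\iint\Psi+O\big(\Lambda^{O(1)}x^{9/20}\big).$$

*Proof.* Replace Ψ by its Fejér mean in θ of order $x^{1/18}$. This costs $\Lambda^{O(1)}x^{4/9+o(1)}$. The zero frequency gives the main term, by Möbius inversion and partial summation.

For a frequency $j\ne0$, expand G in additive characters and apply partial summation. We are left with sums
$$\sum_{n\in I,\ (n,q)=1}e(j\Theta(n)+\beta n),\qquad I\subset[Z,2Z],\quad\sqrt x\le Z\le\Lambda\sqrt x.$$
Expand $1_{(n,q)=1}e(jx\bar n/q)$ in the characters $e(an/q)$. By Weil's bound for Kloosterman sums, the coefficients are $\ll|j|^{1/2}q^{-1/2}x^{o(1)}$. The remaining phase $F(n)=-jx/(qn)$ satisfies $|F'|\le|j|/q$ and $|F''|\asymp|j|x/(qZ^3)$.

There are $O(|j|)$ values of a with $\|\beta+a/q\|\le2|j|/q$. For these, the second derivative test bounds the sum over n by $O(|j|^{1/2}\Lambda^{3/2}q^{1/2}x^{1/4})$. For the others, the Kusmin–Landau inequality gives $O(\|\beta+a/q\|^{-1})$. (See [13] for these three tools.) The total is
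$$\ll x^{o(1)}\big(j^2\Lambda^{3/2}x^{1/4}+|j|^{1/2}q^{1/2}\big).$$
Sum over $|j|\le x^{1/18}$, using $q\le x^{1/2+o(1)}$. ∎

Except at one point in Section 5, we use this lemma with $\Lambda=x^{o(1)}$ and at most $x^{o(1)}$ times, after expanding each $\nu_s$ into marks. The total error is then $O(x^{0.46})$, which we call *negligible*.

**Lemma 6 (a matrix inequality).** *Let $\ell\ge2$ be even. Let $\mathcal R$ be a finite set of numbers $r\ge\ell^4$ with $\mathcal L=\sum1/r\ge1$. Let $M_r$ be fixed Hermitian matrices, and let $\Pi_r$ be independent random orthogonal projections with $\mathbb E\Pi_r=r^{-1}\mathrm{Id}$. Suppose that always*
$$\Pi_rM_r=M_r\Pi_r,\qquad\|M_r\|\le1,\qquad\|\Pi_{r'}M_r\|\le\ell^{-2}\quad(r'\ne r).$$
*Then $A=\sum_r(\Pi_r-1/r)M_r$ satisfies $\mathbb E\langle A^\ell v,v\rangle\le(6\sqrt{\mathcal L})^\ell$ for every fixed unit vector v.*

*Proof.* Put $\Pi_r^\circ=\Pi_r-1/r$ and $A_r=\Pi_r^\circ M_r$. Work in the Hilbert space of square-integrable random vectors. Let $E_r$ be expectation over $\Pi_r$, and let $E_r^\perp=1-E_r$.

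The space is the orthogonal sum, over $I\subset\mathcal R$, of the ranges $H_I$ of $\prod_{r\in I}E_r^\perp\prod_{r\notin I}E_r$. The operator A increases $|I|$ by at most one, and $v\in H_\emptyset$. So it suffices to bound by $6\sqrt{\mathcal L}$ the norm of the compression of A to $H=\bigoplus_{|I|\le\ell}H_I$.

Since $E_rA_rE_r=0$,
$$A=A^++(A^+)^*+A^0,\qquad A^+=\sum_rA_rE_r,\qquad A^0=\sum_rE_r^\perp A_rE_r^\perp.$$
The operator $A^0$ preserves $H_I$, and there it is the compression of $\sum_{r\in I}A_r$. We have $\|A_r\|\le1$, and $\|A_{r'}A_r\|\le2\ell^{-2}$ for $r'\ne r$. The Cotlar–Stein lemma therefore gives $\|A^0\|\le1+\sqrt2$ on H.

If a random vector G is independent of $\Pi_r$ and $r'\ne r$, then
$$\|\Pi_r^\circ G\|\le r^{-1/2}\|G\|,\qquad \|M_{r'}\Pi_r^\circ G\|\le\ell^{-2}\|\Pi_rG\|+\frac{\|G\|}r\le2\ell^{-2}r^{-1/2}\|G\|.$$
Let $F\in H$. The diagonal terms of $\|A^+F\|^2$ total at most $\mathcal L\|F\|^2$. For $r\neq r'$, use $A_rE_r=E_r^\perp A_rE_r$ and the fact that $E_r^\perp$ commutes with $A_{r'}E_{r'}$. This gives
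$$|\langle A_rE_rF,A_{r'}E_{r'}F\rangle|=|\langle A_rE_rE_{r'}^\perp F,\,A_{r'}E_{r'}E_r^\perp F\rangle|\le\frac{2\|E_r^\perp F\|\,\|E_{r'}^\perp F\|}{\ell^2\sqrt{rr'}}.$$
Since $\sum_r\|E_r^\perp F\|^2\le\ell\|F\|^2$, Cauchy–Schwarz bounds the sum of these terms by $2\mathcal L\ell^{-1}\|F\|^2$. Hence $\|A^+F\|\le\sqrt{2\mathcal L}\,\|F\|$. Finally, $2\sqrt{2\mathcal L}+1+\sqrt2\le6\sqrt{\mathcal L}$. ∎

## 4. Proof of Proposition 4

### 4.1. Dilation

Let r be any positive integer. Suppose that $Y_r(n)Y_r(n')\ne0$, where $n'=n+qrh$. By (4),
$$r\Theta(n')-r\Theta(n)=\frac{xr^2h}{nn'},$$
and by (1) the right side has absolute value between $\varepsilon|h|/L$ and $4\varepsilon|h|/L$. Both $r\Theta(n)$ and $r\Theta(n')$ lie in $(\varepsilon,2\varepsilon)$ modulo 1. So $|h|\le2L$ forces $|h|\le L$. It follows that "$n'=n+qrh$ with $|h|\le L$" is an equivalence relation on $\{Y_r\neq0\}$.

For $r=1$ its classes are the fibres of $b(\cdot)$. Indeed, each fibre lies in one class modulo q. With fractional parts in braces and $m'=m+qh$, we have
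$$b(m')-b(m)=q\Big(\{\Theta(m')\}-\{\Theta(m)\}-\frac{xh}{mm'}\Big).$$
The bracket is an integer, and it vanishes exactly when $|h|\le L$.

For a given s and a weight w, define
$$T_r(w)=\frac\varepsilon L\sum_{|h|\le L}\sum_nw(n)\,(Y_r\nu_sf)(n)\,\overline{(Y_r\nu_sf)(n+qrh)}.$$
The equivalence relation shows that $T_r(1)\ge0$ for every r. If $r\in\mathcal R_s$, then (A2) gives $T_r(1_{r\mid n})=S_s(f)$. Hence, with s determined by r,
$$\sum_sw_sS_s(f)=\sum_{r\in\mathcal R}\frac{T_r(1)}{r^2}+\sum_{r\in\mathcal R}\frac1r\,T_r\Big(1_{r\mid n}-\frac1r\Big).\tag{5}$$
We show that the first sum is $O(\rho X)$ and the second is $O(\rho X\sqrt{\mathcal L})$.

### 4.2. The first sum

Fix s and put $R=2^s$. Take a fixed smooth $v\ge1_{[1,2]}$ supported in $[1/2,4]$. By positivity it suffices to prove
$$\sum_{r\in\mathbb N}v(r/R)\,T_r(1)\ll\rho XR^2e^{-J}.\tag{6}$$
By $\varepsilon Y_r\le1$, Lemma 5, (2) and (3), the terms with $h=0$ contribute $O(\rho XR^2s\Gamma/L)$. This is acceptable by (1).

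Now fix $h\ne0$ and $z=(n,h)$. Write $h=zh_0$, $n=zn_0$ and $n'=n+qrh=zn_0'$. Put $Q=q|h_0|$. Summing over n and r amounts to summing over $n_0\equiv n_0'\pmod Q$, both coprime to Q.

Expand the two copies of U in Fourier series, with frequencies $j,j'$, and put $K=j+j'$. By (4), the resulting phase is
$$e\Big(\frac{Krx\bar n}q\Big)\,e\Big(-\frac{Krx}{qn}+\frac{j'xr^2h}{nn'}\Big).\tag{7}$$

The map $1+qh_0a\mapsto e(Kx\bar za/q)$ is a character of a subgroup of $(\mathbb Z/qQ\mathbb Z)^\times$. Extend it to a Dirichlet character ψ modulo $qQ$. The first factor in (7) is then $\psi(n_0')\overline{\psi(n_0)}$.

For the second factor, put
$$\zeta=qh/X=o(1),\qquad \alpha=\log\frac n{RX},\qquad y=\zeta^{-1}\log\frac{n'}n.$$
Then $rX/n=(e^{\zeta y}-1)/\zeta$, so
$$\frac{Krx}{qn}=\frac{Kx}{qX}\,y+K\frac{xh}{X^2}\cdot\frac{e^{\zeta y}-1-\zeta y}{\zeta^2}.$$
Recall that $x|h|/X^2\le4\varepsilon$. The second factor in (7), multiplied by the cutoff v and the two cutoffs u, is therefore
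$$e\big(-Kxy/(qX)\big)\,W(\alpha,y).$$
Here W is smooth, is supported in a fixed compact set, and has i-th derivatives $O_i((1+\varepsilon|j|+\varepsilon|j'|)^i)$.

Write $W(\alpha,y)=\iint\widehat W(t_1,t_2)e^{i(t_1\alpha+t_2y)}\,dt_1dt_2$. Then
$$\widehat U(j)\widehat U(j')\widehat W(t_1,t_2)\ll_A(1+\varepsilon|j|+\varepsilon|j'|+|t_1|+|t_2|)^{-A}.\tag{8}$$
Define $\mathcal D=\mathcal D_0\mathcal D_1$, where
$$\mathcal D_0(\chi,t)=\frac1{|\mathcal E_s|}\sum_{p\in\mathcal E_s}p\,\sigma_p(\chi\bar\psi)(p)\,p^{it},\qquad \mathcal D_1(\chi,t)=\sum_{m\le8X/z}(\nu f)(zm)(\chi\bar\psi)(m)\,m^{it}.$$
By (A2), the coefficient of $(\chi\bar\psi)(n_0)n_0^{it}$ in $\mathcal D$ is $(\nu_sf)(zn_0)$ throughout the relevant range $zn_0\le8RX$. By orthogonality, the $(j,j')$ term has absolute value at most
$$\iint\frac{|\widehat U(j)\widehat U(j')\widehat W(t_1,t_2)|}{\varphi(Q)}\sum_{\chi\bmod Q}|\mathcal D(\chi,t_1-t)\,\mathcal D(\chi,-t)|\,dt_1dt_2,$$
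where $t=\zeta^{-1}(t_2-2\pi Kx/(qX))$.

By (8), we may discard the range where one of $|j|,|j'|,|t_1|,|t_2|$ exceeds $x^{1/10}$. As $t_2$ runs over a unit interval, t runs over an interval of length $T=X/(q|h|)$. We claim that, for every interval $I\subset[-x^2,x^2]$ of this length,
$$\frac1{\varphi(Q)T}\sum_{\chi\bmod Q}\int_I|\mathcal D(\chi,t)|^2dt\ll XR^{2-\delta}.\tag{9}$$
This proves (6), by Cauchy–Schwarz and (8), because the sums over $h,z,j,j'$ cost only $R^{o(1)}$.

To prove (9), note that $XR^{-o(1)}\le\varphi(Q)T\le QT\le X$. The hybrid mean value theorem [14, Chapter 6] gives
$$\sum_{\chi\bmod Q}\int_I\Big|\sum_{n\le M}a_n\chi(n)n^{it}\Big|^2dt\ll(X+M)\sum|a_n|^2.$$
Apply it to $\mathcal D_1$, using $\nu\le3L^2=R^{o(1)}$. The pairs $(\chi,t)$ with $|\mathcal D_0|\le R^{1-\delta}$ contribute $\ll X^2R^{2-2\delta+o(1)}$ to the sum of integrals in (9).

Next apply it to $(\mathcal D_0/R)^a$, where $a=\lceil\log X/\log R\rceil$. The $2a$-th moment is
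$$\ll(2R)^a\,a!\,(Cs/R)^a=x^{o(1)}.$$
So the remaining pairs have total measure at most $R^{2\delta a}x^{o(1)}=x^{\delta+o(1)}$. Expanding ν and using (A2) and (A3) gives $|\mathcal D|\le x^{1/2-\delta+o(1)}$. These pairs therefore contribute at most $x^{1-\delta+o(1)}$. This proves (9).

### 4.3. The second sum as a quadratic form

Put $\ell=2\lceil(\log x)^{3/4}\rceil$.

A *list* ω consists of an ordered k-tuple from each $\mathcal P_i$, with repetitions allowed, and one prime from each $\mathcal E_s$. Let Ω be the set of lists, and let $D(\omega)$ be the product of all entries of ω. Then
$$\log|\Omega|,\ \log D(\omega)\ll Jk\log P+(\log x)^{2\kappa_2}=o(\ell).\tag{10}$$

A *selection* $\mathbf i$ of type s picks one position in each k-tuple, together with the $\mathcal E_s$ entry. Write c for the product of the selected entries, and put $d=D(\omega)/c$.

A *move* of type s chooses $\mathbf i$ uniformly and replaces the selected entries by the primes of an independent random mark c′. The new list ω′ satisfies $D(\omega')=dc'$. The transition probability $\Pr(\mathbf i,\omega'\mid\omega)$ is symmetric in ω and ω′. If ω is uniform, then c and c′ are independent random marks.

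For $r\in\mathcal R_s$ we always use selections and moves of type s. Define two normalized degrees:
$$\Delta_r(\theta,\omega)=\mathbb E_{\mathbf i}\,U(rd\theta),\qquad \Delta_r'(y)=\frac1L\sum_{|h|\le L}\nu(y+qrh).$$
Let Φ equal 1 on $[0,2]$, vanish on $[3,\infty)$, and be linear in between. Call an integer y *good* (for r) if $\nu(y)\le L\ell^{-6}$ and $\Delta'_r(y)\le6$. Goodness depends only on y modulo the primes in $\bigcup\mathcal P_i$.

The vertex set is
$$V=\{(n,\omega):\ (n,q)=1,\ 1\le n\le4XD(\omega)/L^2\}.$$
The upper bound on n is automatic when $Y_{rd}(n)\ne0$. For an integer ξ put
$$a_r^\xi(n,\omega,\mathbf i)=c\,Y_{rd}(n)\,1_{D(\omega)\mid n-\xi}\cdot\Phi\big(\Delta_r(\Theta(n),\omega)\big)\,1_{(n-\xi)/d\text{ good}}.$$
We call the last two factors the *cutoffs*. Let $M_r^\xi$ be the symmetric matrix whose entry at $((n,\omega),(n',\omega'))$ is
$$\frac\varepsilon{rL^3}\sum_{\mathbf i}\Pr(\mathbf i,\omega'\mid\omega)\sum_{|h|\le L}1_{n'=n+qrdh}\;a_r^\xi(n,\omega,\mathbf i)\,a_r^\xi(n',\omega',\mathbf i).$$
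Let $\Pi_r^\xi$ be the projection onto the vertices with $n\equiv\xi\pmod r$. It commutes with $M_r^\xi$. Put
$$A_\xi=\sum_{r\in\mathcal R}(\Pi_r^\xi-1/r)M_r^\xi,\qquad F(n,\omega)=f(n)1_{D(\omega)\mid n},\qquad \mathcal V=|\Omega|\rho X/L^2.$$
Then $\|F\|^2\ll\mathcal V$, and $|V|\le e^\ell\mathcal V$ by (10). We claim that
$$\sum_{r\in\mathcal R}\frac1r\,T_r\Big(1_{r\mid n}-\frac1r\Big)=\frac{L^2}{|\Omega|}\langle A_0F,F\rangle+O(\rho X).\tag{11}$$
Without the cutoffs, (11) is an exact identity: substitute $n=dy$, use (A2), and average over the independent marks c and c′. It remains to bound the effect of the cutoffs.

### 4.4. The cost of the cutoffs

Take two selections from one list, with data $(c,d)$ and $(\tilde c,\tilde d)$. Parseval's identity bounds the covariance in θ of $U(rd\theta)$ and $U(r\tilde d\theta)$ by
$$\sum_{j\ne0}\Big|\widehat U\Big(\frac{jd}{(d,\tilde d)}\Big)\Big|\ll\frac{(d,\tilde d)}{\varepsilon d}\le\frac{\gcd(c^\flat,\tilde c^\flat)}{\varepsilon L^2}.$$
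For a random list and independent selections, the two primes from $\mathcal P_i$ agree with probability at most $2/k$, independently in i. So the mean of this gcd is at most Γ. Since $\int\Delta_r\,d\theta\le1$,
$$\mathbb E_\omega\int_0^1\Delta_r1_{\Delta_r>2}\,d\theta\ll\mathbb E_\omega\operatorname{Var}_\theta\Delta_r\ll e^{-2J}.\tag{12}$$

Define $\Delta''$ like $\Delta'_r$, but with the sum over $|h|\le2L$. Its mean is at most 5, and its variance is $O(\Gamma/L)$ by (2) and (3). We have $\Delta_r'(y+qrj)\le\Delta''(y)$ for $|j|\le L$. Averaging over these translations gives
$$\mathbb E_y\big[\nu\Delta_r'1_{\Delta_r'>6}\big]\le\mathbb E_y\big[(\Delta'')^21_{\Delta''>6}\big]\ll\Gamma/L.$$
The other bad y contribute at most $6\ell^6L^{-1}\mathbb E_y\nu^2\ll\ell^6\Gamma/L$. Thus
$$\mathbb E_y\big[\nu(y)\Delta_r'(y)1_{y\text{ bad}}\big]\ll e^{-J}.\tag{13}$$

By symmetry we need only consider a failed cutoff at the first endpoint of an edge. At the second endpoint use $\varepsilon Y_{rd}\le1$. Bound $|1_{r\mid n}-1/r|$ by $1_{r\mid n}+1/r$, which has mean $2/r$, and apply Lemma 5. Apart from negligible errors, the cost for a given r is
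$$\ll\frac{\rho X}r\,\mathbb E_{\omega,\mathbf i}\int_0^1U(rd\theta)\,\mathbb E_y\Big[\big(1_{\Delta_r(\theta,\omega)>2}+1_{y\text{ bad}}\big)\,c1_{c\mid y}\,\frac1L\sum_{|h|\le L}\nu_s(y+qrh)\Big]d\theta.$$

For the first indicator, the mean over y is $O(1)$ for every c, by (2) and (3). Then (12) applies.

For the second indicator, averaging over c replaces $c1_{c\mid y}$ by $\nu_s(y)$. The term $h=0$ gives $O(s\Gamma/L)$. If $h\ne0$, then $\beta_s(y)\beta_s(y+qrh)$ has mean at most 1, because the primes of $\mathcal E_s$ exceed L. It is also independent of the residues of y modulo the primes in $\bigcup\mathcal P_i$. So (13) applies.

The total cost is $O(\rho X\mathcal Le^{-J})$, which proves (11).

### 4.5. The trace

Choose ξ uniformly modulo the $(k+1)$-st power of the product of all primes in the sets $\mathcal P_i$, $\mathcal E_s$ and $\mathcal R_s$. Its components at different primes are independent. We first prove that, for every vertex v,
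$$\mathbb E_\xi(A_\xi^\ell)_{vv}\le(C\sqrt{\mathcal L})^\ell.\tag{14}$$

Write $v=(n_v,\omega_v)$. By (10), walks of length ℓ from v stay among the vertices $(n_v+qj,\omega)$ with $|j|\le e^{\ell/2}$. There are at most $e^\ell$ such vertices. Restrict all matrices to them.

For such a vertex $(n,\omega)$, a prime $r\in\mathcal R_s$ and a selection $\mathbf i$, put $y=(n-\xi)/d$. Set $b_h=\nu(y+qrh)/L$ if y is an integer and both y and $y+qrh$ are good. Otherwise set $b_h=0$. Then
$$\sum_{|h|\le L}b_h\le6,\qquad 0\le b_h\le\ell^{-6}.$$
We have $c\asymp rL^2$, $\varepsilon Y_{rd}\le1$ and $\Delta_r\Phi(\Delta_r)\le3$. Hence the row sum of $M_r^\xi$ at $(n,\omega)$ is
$$\ll\max_{\mathbf i}\sum_{|h|\le L}b_h\,\beta_s(n+qrdh-\xi).$$
Here we used that d has no prime factor in $\mathcal E_s$.

Let $r'\in\mathcal R$ with $r'\ne r$. For each $\mathbf i$, a residue class modulo r′ contains at most one of the numbers $n+qrdh$. So the part of the row sum coming from any one class modulo r′ is
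$$\ll\ell^{-4}\max_{\mathbf i,h}\ \ell^{-2}\beta_s(n+qrdh-\xi).$$

Let Z be any of the variables $\sum_hb_h\beta_s(n+qrdh-\xi)$ or $\ell^{-2}\beta_s(n+qrdh-\xi)$. Condition on ξ at the primes outside $\mathcal E_s$, which fixes the $b_h$. Then Z is a sum of independent nonnegative variables indexed by $p\in\mathcal E_s$, with total mean at most 6. Each summand is $O(s\ell^{-2})$, and so at most $1/\ell$, because p divides $n+qrdh-\xi$ for at most one h. Since $e^t\le1+2t$ on $[0,1]$,
$$\mathbb EZ^\ell\le\mathbb Ee^{\ell Z}\le e^{12\ell}.$$

There are at most $e^{2\ell}$ variables Z in all. For a suitable constant $C_1$, the quantity $K_\xi=C_1(1+\max Z)$ therefore satisfies $\mathbb EK_\xi^\ell\le C_2^\ell$, and Schur's test gives
$$\|M_r^\xi\|\le K_\xi,\qquad\|\Pi_{r'}^\xi M_r^\xi\|\le K_\xi\,\ell^{-2}\quad(r'\neq r).$$
Neither $K_\xi$ nor any $M_r^\xi$ depends on ξ modulo the primes in $\mathcal R$. Condition on the other components of ξ and apply Lemma 6 to the matrices $M_r^\xi/K_\xi$. This proves (14).

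Next we show that, uniformly in ξ,
$$\operatorname{Tr}A_\xi^\ell=\operatorname{Tr}A_0^\ell+O(x^{0.46}).\tag{15}$$
Expand the trace into closed walks. Fix the starting list and, at each step, the prime r, the move and the shift h. The number of choices is
$$\exp\big(O(\ell(\log x)^{\kappa_2})\big)=x^{o(1)},$$
since $\kappa_2<1/4$. It remains to sum over the starting integer n.

By (4), the summand has the form $\Psi(n,\Theta(n))\,G(n-\xi)$. The function Ψ collects the factors $Y_{rd}$ and Φ. The function G collects the divisibility conditions, the goodness conditions and the factors $\Pi_r^\xi-1/r$. A walk involves only the starting list, the primes in $\bigcup\mathcal P_i$, ℓ new marks and ℓ primes r. So the sizes, the Lipschitz constant and the period are also $\exp(O(\ell(\log x)^{\kappa_2}))$. Lemma 5 applies, and its main term is independent of ξ. This proves (15).

By (14) and (15), $\operatorname{Tr}A_0^\ell\le\mathcal V(C_3\sqrt{\mathcal L})^\ell$. The matrix $A_0^\ell$ is positive semidefinite, so each entry is bounded by the mean of the two corresponding diagonal entries. Each row has at most $e^\ell$ nonzero entries, and $|F|\le1$. The spectral theorem and Hölder's inequality now give
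$$|\langle A_0F,F\rangle|^\ell\le\|F\|^{2\ell-2}\langle A_0^\ell F,F\rangle\le\|F\|^{2\ell-2}e^\ell\operatorname{Tr}A_0^\ell.$$
Hence $\langle A_0F,F\rangle\ll\mathcal V\sqrt{\mathcal L}$. Together with (5), (6) and (11), this proves Proposition 4. ∎

## 5. Proof of Theorem 1

### Reduction

Write $x_0$ for the bound x in the theorem. Pass to a subprogression whose difference q is divisible by all primes up to $\log\log x_0$ and whose terms are coprime to q. This can be done keeping $N_1\ge|\mathcal A_0|/(\log x_0)^2$ terms.

Every term x in its middle third satisfies $x\gg qN_1\ge x_0^{1/3}$ and $\sqrt x\,e^{-2J}\le N_1/(\log x_0)^2$. So the middle third is covered by disjoint blocks $\mathcal A\subset\mathcal A_0$ of the form in Section 2. It suffices to find $Nx^{-o(1)}$ suitable integers in each block. We may assume η < 1/2.

### Two admissible functions

Let $j=\lceil1/\eta\rceil$. Let $\mathcal K$ be the set of products of j primes, not dividing q, from the interval
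$$\big(x^{(1/2-2\eta/3)/j},\ x^{(1/2-\eta/3)/j}\big].$$
Put
$$H(n)=\#\{a\in\mathcal K:a\mid n\},\qquad\gamma=\sum_{a\in\mathcal K}\frac1a\asymp1.$$
We have $H(n)\ll1$ for $n\le x$. If $n\le x^{1/2+\eta/3}$ and $H(n)>0$, then n is $x^\eta$-smooth.

Let λ be the Liouville function, and set $f_1=H-\gamma$ and $f_2=\lambda H$. After division by a constant, both functions satisfy (A1) and (A2).

To check (A3), let χ have modulus $Q=q^2h$ as in (A3). There is a fixed α > 0 such that, for $0<y\le x$ and $|t|\le x^2$,
$$\sum_{n\le y}\chi(n)n^{it}=1_{\chi=\chi_0}\frac{\varphi(Q)}Q\frac{y^{1+it}}{1+it}+O(y^{1-\alpha}x^{\alpha\eta/10}),\tag{16}$$
$$\sum_{n\le y}\lambda(n)\chi(n)n^{it}\ll y^{1-\alpha}x^{\alpha\eta/10}.\tag{17}$$
Indeed, (Z) and Littlewood's three-circles argument give $L(\sigma+it,\chi)^{\pm1}\ll(Q(2+|t|))^{o(1)}$, away from the pole, in any fixed half-plane strictly to the right of $\max(\sigma_0,1/2)$. Perron's formula then gives (16) and (17).

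If $q=x^{o(1)}$, then (16) holds without (Z). Richert's bound for the Hurwitz zeta function (see [15, Theorem 1]) gives
$$L(\sigma+it,\chi)\ll Q\,(2+|t|)^{C(1-\sigma)^{3/2}}\log(2+|t|)$$
for $1/2\le\sigma\le1$, away from the pole. Perron's formula gives (16) once α is small in terms of η.

Now apply (16) and (17) with $y/a$ in place of y, and sum over $a\in\mathcal K$ with weights $\chi(a)a^{it}$ and $\lambda(a)\chi(a)a^{it}$ respectively. Every such a is coprime to Q, so the main terms for $f_1$ cancel exactly. The errors total
$$\ll y^{1-\alpha}x^{\alpha(1/2-\eta/3)+\alpha\eta/10}.$$
This gives (A3) with $\delta=\alpha\eta/20$.

By Proposition 4 we may therefore fix s with
$$S_s(f_1)+S_s(f_2)\ll\rho X/\sqrt{\mathcal L}=o(\rho X).\tag{18}$$

### The main term

Let $Z(b)=\sum_{b(m)=b}Y(m)$. Suppose that $b\in[0.6B,0.8B]$ is coprime to q. There are $\gg N/b\gg L$ values of t for which $m=(x+qt)/b$ is an integer and $t/(\varepsilon m)\in[1.2,1.8]$. For these, $m/X\in[1.2,1.7]$. Hence $Z(b)\gg L/\varepsilon$.

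By Section 4.1, Lemma 5 and (2), up to a negligible error,
$$\frac\varepsilon L\sum_b|Z_s(b;1)-Z(b)|^2=\frac\rho L\sum_{|h|\le L}I(h)\,\mathbb E_{c,c'}\big(g1_{g\mid h}-1\big),$$
where $g=(c,c')$ and
$$I(h)=\varepsilon\iint u\Big(\frac tX\Big)u\Big(\frac{t+qh}X\Big)U(\theta)\,U\Big(\theta+\frac{xh}{t(t+qh)}\Big)\,d\theta\,dt.$$
By (1), $I(h)\ll X$ and $I'(h)\ll X/L$. Partial sums of $g1_{g\mid h}-1$ are $O(g)$. Partial summation and (3) give
$$\frac\varepsilon L\sum_b|Z_s(b;1)-Z(b)|^2\ll\rho Xs\Gamma/L=o(\rho X).\tag{19}$$

Note that $X=BL/(4\varepsilon)$. By (18) and (19), all but $o(\rho B)$ of the integers $b\in[0.6B,0.8B]$ coprime to q satisfy
$$Z_s(b;1)\gg L/\varepsilon,\qquad |Z_s(b;f_1)|+|Z_s(b;f_2)|=o(L/\varepsilon).$$
Counting the multiples of each $a\in\mathcal K$ shows that $\sum H(b)\gg\rho B$, where the sum is over $b\in[0.6B,0.8B]$ coprime to q. Since H is bounded, $\gg\rho B$ of the non-exceptional b are $x^\eta$-smooth. For each of them,
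$$\sum_{b(m)=b}Y(m)\nu_s(m)H(m)\big(1\pm\lambda(mb)\big)=\gamma Z_s(b;1)+Z_s(b;f_1)\pm\lambda(b)Z_s(b;f_2)\gg L/\varepsilon.$$

Give each m the weight $Y(m)\nu_s(m)$. We have shown that the m for which $mb(m)$ is $x^\eta$-smooth, with the prescribed value of λ, have total weight $\gg\rho X$. If the sign is not prescribed, then $f_2$ and (17) are not needed.

### Removing square factors

Suppose that $p^2\mid mb(m)$. Then $p\nmid q$, so $p>\log\log x$. Fix a sufficiently small absolute constant $\delta_0>0$.

First let $p\le x^{\delta_0}$. For some $i\in\{0,1,2\}$ we have $p^i\mid b(m)$ and $p^2\mid n$, where $n=p^im$. Then
$$n\in[p^iX,2p^iX],\qquad\Theta(n)\in(0,2\varepsilon/p^i),\qquad Y(m)\nu_s(m)\le\varepsilon^{-1}\nu_s(n).$$
Apply Lemma 5 with a Lipschitz majorant and $\Lambda=p^{O(1)}x^{o(1)}$. The weight of these m is
$$\ll\rho X\,\frac{\mathbb E_c\gcd(c,p^2)}{p^2}+p^{O(1)}x^{0.46}.$$
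The sum over p is $\ll\rho X(1/\log\log x+J/P)+x^{0.47}=o(\rho X)$.

For larger p, note that each element of $\mathcal A$ carries total weight at most $x^{o(1)}$, by the divisor bound. The primes $x^{\delta_0}<p\le x^{2/5}$ affect $O(Nx^{-\delta_0}+x^{2/5})$ elements.

If $p>x^{2/5}$, the element is $ap^2$ with $a\le2x^{1/5}$. For each a, the prime p lies in one of at most $x^{o(1)}$ classes modulo q, and in an interval of length at most $qN/\sqrt x\le q$. This affects at most $x^{1/5+o(1)}$ elements.

So the non-squarefree elements have total weight $o(\rho X)$. The remaining weight is $\gg\rho X$, and it is carried by at least $Xx^{-o(1)}\ge Nx^{-o(1)}$ elements of $\mathcal A$. Each of them is squarefree and $x^\eta$-smooth, and has the prescribed value of μ. This proves Theorem 1. ∎
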